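\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,bm}
\usepackage[centering]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\les}{\leqslant}
\newcommand{\ges}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Chacon's system along polynomials]{Equidistribution of Chacon's system along polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every orbit of Chacon's system is equidistributed along every non-constant integer polynomial, at integer and at prime arguments, and that the resulting sequences are orthogonal to the M\"obius function. The result holds jointly for polynomials with pairwise non-proportional derivatives, and for an uncountable family of rank-one systems. For weakly mixing systems, equidistribution of all orbits was known along the squares under a strong rigidity assumption.
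\end{abstract}

\maketitle

\section{Introduction}

The Chacon sequence is the limit of the words given by $B_0=0$ and $B_{j+1}=B_jB_j1B_j$. The first of them are
$$
B_0=0,\qquad B_1=0010,\qquad B_2=0010\,0010\,1\,0010 .
$$
The subshift generated by this sequence is a basic example of a system which is weakly mixing but not mixing~\cite{Chacon}. It has minimal self-joinings~\cite{dJRS}, so it is not rigid and has no non-trivial factors.

More generally, fix integers $b\ges3$ and $A\ges1$. For each $j\ges0$ take non-negative integers $a_{j,1},\dots,a_{j,b-1}$ which have sum $A$ and are not all equal, and put
$$
B_0=0,\qquad B_{j+1}=B_j\,1^{a_{j,1}}\,B_j\,1^{a_{j,2}}\cdots 1^{a_{j,b-1}}\,B_j .
$$
Let $w=w(0)w(1)\ldots$ be the limit word, $X\subset\{0,1\}^{\Z}$ the set of sequences all of whose finite subwords occur in $w$, and $T$ the shift. We call $(X,T)$ a system of \textit{Chacon type}. For every $j$, a point of $X$ consists of copies of $B_j$ separated by at most $A$ ones. Hence there is a unique invariant probability measure $\nu$, and every orbit is equidistributed for it. Choosing between $B_jB_j1B_j$ and $B_j1B_jB_j$ at each step already gives uncountably many weakly mixing examples.

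We are interested in the orbits sampled at polynomial times. In a weakly mixing system the averages
\begin{equation}\label{average}
\frac1N\sum_{n\les N}f\bigl(T^{P(n)}x\bigr)
\end{equation}
tend to $\int f\,d\nu$ for \textit{almost every} $x$, by a theorem of Bourgain~\cite{Bou89}. Bergelson~\cite{Berg} obtained the corresponding limit in $L^2$ for products of several such terms. Convergence at \textit{every} point does not follow from qualitative assumptions like unique ergodicity, as was shown by Pavlov~\cite{Pavlov}. It holds for nilsystems~\cite{Leibman}. For horocycle flows it is the subject of conjectures of Shah and Margulis, see~\cite{Venkatesh}. The first weakly mixing systems with all orbits equidistributed along the squares were found by Kasprzak~\cite{Kas}. That method needs very fast rigidity, so it does not apply to Chacon's system.

There is a parallel question with the M\"obius function as a weight in~\eqref{average}. For Chacon's system and $P(n)=n$, orthogonality is due to Bourgain~\cite{Bou13} and to El Abdalaoui, Lema\'nczyk and de la Rue~\cite{ALR}. Eisner~\cite{Eisner} conjectured it for all polynomials and all minimal systems of zero entropy. This \textit{polynomial Sarnak conjecture} is true for nilsystems~\cite{GT} but false in general~\cite{KLR,LS}, so it has to be decided for each system separately.

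We answer both questions for the systems of Chacon type.

\begin{theorem}\label{thm1}
Let $(X,T)$ be a system of Chacon type such that all powers $T^v$, $v\ges1$, are ergodic for $\nu$. Let $P_1,\dots,P_s\in\Z[n]$ be non-constant polynomials with pairwise non-proportional derivatives, let $f_1,\dots,f_s\in C(X)$, and put
$$
F(n)=\prod_{i=1}^s f_i\bigl(T^{P_i(n)}x_i\bigr),\qquad \mathcal I=\prod_{i=1}^s\int_X f_i\,d\nu .
$$
Then, as $N\to+\infty$,
$$
\frac1N\sum_{n\les N}F(n)\to\mathcal I,\qquad
\frac1N\sum_{n\les N}\Lambda(n)F(n)\to\mathcal I,\qquad
\frac1N\sum_{n\les N}\mu(n)F(n)\to0,
$$
uniformly in $x_1,\dots,x_s\in X$.
\end{theorem}

For $s=1$ every non-constant polynomial is allowed. The ergodicity of the powers follows from weak mixing, and the choice $P(n)=vn$ shows that it is necessary. We know of no published case of the theorem with a polynomial of degree at least two.

If $\deg P\ges2$, the theorem applies to $P(n),P(n+1),\dots,P(n+s-1)$. For instance, in the Chacon sequence along the squares or the cubes, every word with $k$ zeros and $l$ ones has frequency $(2/3)^k(1/3)^l$. This can be compared with the normality of the Thue--Morse sequence along the squares~\cite{DMR19}. Our proof does not cover proportional pairs such as $n^2$ and $3n^2$, nor general rank-one constructions in which $b$ and $A$ vary with $j$.

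\subsection{Sketch of the proof}

Let $\delta_j(x)\in\{0,\dots,b-1\}$ be the residue of $\floor{x/b^j}$ modulo $b$, and set
$$
\lambda=1+\frac{A}{b-1},\qquad \psi_j(u)=a_{j,1}+\dots+a_{j,u}-\frac{uA}{b-1}\quad(0\les u<b).
$$
The zeros of $w$ are at the positions $\lambda m+\sigma(m)$, $m\ges0$, where
$$
\sigma(m)=\sum_{j\ges0}\psi_j(\delta_j(m)).
$$
For the Chacon sequence, $-2\sigma(m)$ is the number of ones in the ternary expansion of $m$. Thus the copies of $B_j$ are spaced periodically up to a displacement given by a digital function. We will show that at the times $P(n)$ the distribution of this displacement is almost invariant under translation by $A!$. The theorem then follows from the unique ergodicity of $T^{A!}$.

The almost invariance comes from an exponential sum estimate. For large $N$ define $j_0$ by $b^{j_0}\les(\log N)^2<b^{j_0+1}$, take any integer $j_1\ges\log N$, and put
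$$
\tilde\sigma(x)=\sum_{j_0\les j<j_1}\psi_j(\delta_j(x))\quad(x\in\R),\qquad q_0=A+b-1,\qquad q=q_0b^{j_0}.
$$
The letter $\chi$ always denotes a $q$-periodic function on $\Z$ with $|\chi|\les1$.

\begin{proposition}\label{prop1}
Let $P_1,\dots,P_s$ be as in Theorem~\ref{thm1}, let $\alpha$ be one of the functions $1,\Lambda,\mu$, and let $\eta>0$. There is $c>0$ such that
$$
\sum_{n\les N}\alpha(n)\chi(n)\,e\biggl(\sum_{i=1}^s\xi_i\,\tilde\sigma\Bigl(\frac{P_i(n)}{\lambda}+\beta_i\Bigr)\biggr)\ll N^{1-c},
$$
uniformly in $j_1$, in $\chi$, and in $\bm\beta,\bm\xi\in\R^s$ with $\norm{A!\,\xi_1}\ges\eta$.
\end{proposition}

All three weights are handled by one bound, in which the polynomials may depend on additional variables $\bm m=(m_1,\dots,m_r)$.

\begin{proposition}\label{prop2}
Let $d,s\ges1$ and $r\ges0$ be integers, and let $\delta,\eta>0$. There are $C,c>0$ with the following property. Let $N_0,\dots,N_r$ be integers in $[N^\delta,N]$. Let $R_1,\dots,R_s\in\Z[\bm m,n]$ have total degree at most $d$ and coefficients bounded by $H$, and assume that the polynomials $\partial R_i/\partial n$ are non-zero and pairwise non-proportional. If $\norm{A!\,\xi_1}\ges\eta$, then
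\begin{multline}\label{main}
\sum_{m_1\les N_1}\dots\sum_{m_r\les N_r}\ \max_{I,\chi,\bm\beta}\ \biggl|\sum_{n\in I}\chi(n)\,e\biggl(\sum_{i=1}^s\xi_i\,\tilde\sigma\Bigl(\frac{R_i(\bm m,n)}{\lambda}+\beta_i\Bigr)\biggr)\biggr|\\
\ll H^CN_0N_1\cdots N_r\,N^{-c},
\end{multline}
where $I$ runs over the subintervals of $[1,N_0]$. All constants depend only on $b,A,d,s,r,\delta,\eta$.
\end{proposition}

Sums of this kind go back to Gelfond~\cite{Gelfond}. For the sum of digits they were estimated along the squares by Mauduit and Rivat~\cite{MR}, along polynomials in large prime bases by Drmota, Mauduit and Rivat~\cite{DMR11}, and along the cubes, in the Thue--Morse case, by Spiegelhofer~\cite{Sp23}.

We use the strategy that Spiegelhofer~\cite{Sp20} introduced for linear sequences. The digits are divided into blocks, every block but one is removed with a shift of $n$ that does not change it, and the last block is estimated by a Gowers norm. This method was developed further in~\cite{DMS}, and was applied to two sequences at once in~\cite{Shubin}. For a polynomial of higher degree the shifts interact, since their products occur in the Taylor expansion. The proof has three steps.

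First, we take $g$ to be a power of $b$ of size a small power of $N$, and consider shifts by $q_0L\sum_{k\in K}g^kt_k$ with small $t_k$. A product of such shifts only moves the base-$g$ digits of a Taylor coefficient. So $t_k$ has almost no effect on block number $y$ if the Taylor coefficients have zero digits at the positions $y-k-k_2-\dots-k_d$, where $k_2,\dots,k_d\in K$. We construct $K$ so that $k$ can be chosen for every $y$ with all these positions lying in one set $Z$ of arbitrarily small density. This is an instance of the phenomenon of sets with many differences and few sums, studied by Haight~\cite{Haight} and Ruzsa~\cite{Ruzsa}.

Second, we use the multiplier $L$ to prescribe the digits on $Z$. As $Z$ is sparse, this involves so few frequencies that the saving in Weyl's inequality is enough.

Third, we bound the Gowers norm of the remaining block by a recursion on the carries, of the type used in~\cite{Kon,FK}.

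\subsection{Plan of the paper}

Theorem~\ref{thm1} is derived from Proposition~\ref{prop1} in Section~\ref{s_thm}, and Proposition~\ref{prop1} from Proposition~\ref{prop2} in Section~\ref{s_prop1}. Sections~\ref{s_positions}--\ref{s_final} contain the proof of Proposition~\ref{prop2}.

\subsection{Notation}

We write $e(x)=e^{2\pi ix}$, $\{x\}$ for the fractional part, and $\norm x$ for the distance from $x$ to $\Z$. The symbol $\E$ denotes the average over a finite set. For a set $K$ of integers, $dK$ is the set of sums of $d$ elements of $K$, with repetitions allowed. The number $\varepsilon>0$ is arbitrarily small, and implied constants may depend on it. Throughout, $N$ is large in terms of the fixed parameters.

\section{Proof of Theorem~\ref{thm1}}\label{s_thm}

We begin by locating the words $B_j$ in $w$.

\begin{lemma}\label{location}
Let $j\ges0$. Then $|B_j|=\lambda b^j-\lambda+1$, and for every non-negative multiple $m$ of $b^j$ a copy of $B_j$ starts in $w$ at the position $\tau(m):=\lambda m+\sigma(m)$. Moreover,
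$$
|\sigma(m)-\sigma(m')|\les(2j+1)A\qquad\text{for all } m,m'\ges0 \text{ with } |m-m'|\les b^j .
$$
\end{lemma}

\begin{proof}
The length follows from $|B_{j+1}|=b|B_j|+A$. Inside $B_{i+1}$, the copy of $B_i$ with number $u\in\{0,\dots,b-1\}$ starts at
$$
u|B_i|+a_{i,1}+\dots+a_{i,u}=\lambda ub^i+\psi_i(u).
$$
Summing over $i\ges j$ with $u=\delta_i(m)$ gives the position.

Since $|\psi_i|\les A$, the lowest $j$ digits contribute at most $2jA$ to $|\sigma(m)-\sigma(m')|$. The numbers $\floor{m/b^j}$ and $\floor{m'/b^j}$ differ by at most one. As $\psi_i(0)=\psi_i(b-1)=0$, the other digits contribute at most one difference $\psi_i(u+1)-\psi_i(u)$, which is bounded by $A$.
\end{proof}

Put $v=A!$ and let $\alpha\in\{1,\Lambda,\mu\}$. We will show that, uniformly in $x_1,\dots,x_s$,
\begin{equation}\label{invariance}
\frac1N\sum_{n\les N}\alpha(n)\Bigl(f_1\bigl(T^{P_1(n)}x_1\bigr)-f_1\bigl(T^{P_1(n)+v}x_1\bigr)\Bigr)\prod_{i=2}^sf_i\bigl(T^{P_i(n)}x_i\bigr)\to0 .
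\end{equation}

Let us first see that this is enough. If $\nu'$ is a $T^v$-invariant probability measure, then $v^{-1}\sum_{0\les l<v}T^l\nu'=\nu$. So $\nu'$ is absolutely continuous with respect to $\nu$, and $\nu'=\nu$ by the ergodicity of $T^v$. Therefore $J^{-1}\sum_{0\les l<J}f_1\circ T^{lv}$ tends to $\int f_1\,d\nu$ uniformly as $J\to+\infty$. By~\eqref{invariance}, applied to the functions $f_1\circ T^{lv}$, and by the bound $\sum_{n\les N}|\alpha(n)|\ll N$, we can replace $f_1$ by its integral in $N^{-1}\sum\alpha(n)F(n)$ with an error $o(1)$. We then do the same with $f_2,\dots,f_s$, and finish with the prime number theorem.

To prove~\eqref{invariance} we may assume that $|f_i|\les1$ and that each $f_i$ depends on finitely many coordinates. Let $d=\max\deg P_i$. There are integers $c_i\ges N^{d+1}$ with $x_i(p)=w(p+c_i)$ for $|p|\les N^{d+1}$. Let $m_i^*$ be the largest integer with $\tau(m_i^*)\les c_i-N^{d+1}$. For $n\les N$ we have
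$$
z_i(n):=\frac{P_i(n)+c_i-\sigma(m_i^*)}{\lambda}\in\bigl[m_i^*,\,m_i^*+3N^{d+1}\bigr].
$$
Take $j_1\ges\log N$ such that all these numbers are less than $b^{j_1}$, and put
$$
U_i(n)=\lambda b^{j_0}\Bigl\{\frac{z_i(n)}{b^{j_0}}\Bigr\},\qquad V_i(n)=\tilde\sigma(z_i(n))-\sigma(m_i^*).
$$
With $m=b^{j_0}\floor{z_i(n)/b^{j_0}}$ we have $\sigma(m)=\tilde\sigma(z_i(n))$, and so
\begin{equation}\label{decomp}
P_i(n)+c_i=\tau(m)+U_i(n)-V_i(n).
\end{equation}
The number $V_i(n)$ lies in $(b-1)^{-1}\Z$, and it is $O(\log N)$ by Lemma~\ref{location}.

Up to an additive constant, $z_i(n)/b^{j_0}$ equals $(b-1)P_i(n)/q$. Thus $U_i$ is $q$-periodic. By Weyl's inequality, the points $(b-1)P_i(n)/q$ with $1\les n\les q$ become equidistributed modulo one as $q\to+\infty$. Hence only $o(q)$ residue classes have some $U_i(n)$ within $(\log N)^{3/2}$ of $0$ or of $\lambda b^{j_0}$. These classes contribute $o(N)$ to $\sum_{n\les N}|\alpha(n)|$. For $\alpha=\Lambda$ this follows from the Brun--Titchmarsh inequality, since the prime factors of $q$ are fixed.

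Let $\tilde f_i(p)$ be the value of $f_i$ read from the word $B_{j_0}$ with the origin at the position $p$. We put $\tilde f_i(p)=0$ if $p$ is not an integer or if the required coordinates fall outside $B_{j_0}$. For $n$ in the remaining classes, \eqref{decomp} and Lemma~\ref{location} give
$$
f_i\bigl(T^{P_i(n)+l}x_i\bigr)=\tilde f_i\bigl(U_i(n)-V_i(n)+l\bigr)\qquad(l=0,v).
$$
For a residue $a$ modulo $q$ and $\bm V\in(b-1)^{-1}\Z^s$ define
$$
\pi_a(\bm V)=\frac1N\sum_{\substack{n\les N,\ n\equiv a\ (q)\\ (V_1(n),\dots,V_s(n))=\bm V}}\alpha(n),
$$
and let $\bm v=(v,0,\dots,0)$. Then the left side of~\eqref{invariance} is bounded in absolute value by
\begin{equation}\label{variation}
\sum_{a \bmod q}\ \sum_{\bm V}\bigl|\pi_a(\bm V)-\pi_a(\bm V-\bm v)\bigr|+o(1).
\end{equation}

Fix $0<\eta<1/4$ and a smooth function $\zeta:\R\to[0,1]$ which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Write
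$$
(1-e(x))\,\zeta(x/\eta)=\sum_{l\in\Z}\omega_l\,e(lx)\qquad(|x|\les1/2).
$$
The trivial bound and two integrations by parts give $\omega_l\ll\min(\eta^2,l^{-2})$, so $\sum|\omega_l|\ll\eta$. Consider the function
$$
\pi_a(\bm V)-\pi_a(\bm V-\bm v)-\sum_l\omega_l\,\pi_a(\bm V-l\bm v).
$$
Its Fourier transform at $\bm\xi$ vanishes if $\norm{v\xi_1}\les\eta$, and is $O_\eta(N^{-c})$ otherwise by Proposition~\ref{prop1}. By Fourier inversion the function itself is $O_\eta(N^{-c})$. There are $O((\log N)^{s+2})$ non-zero terms in~\eqref{variation}, and $\sum_a\sum_{\bm V}|\pi_a(\bm V)|\ll1$. So~\eqref{variation} is $O(\eta)+o(1)$. Letting $\eta\to0$ we obtain~\eqref{invariance}.

\section{Proof of Proposition~\ref{prop1}}\label{s_prop1}

Write the sum as $\sum_{n\les N}\alpha(n)G(n)$. The case $\alpha=1$ is Proposition~\ref{prop2} with $r=0$. For $\alpha=\Lambda$ and $\alpha=\mu$, Vaughan's identity (see~\cite[Section~13.4]{IK}) gives, for $0<\delta<1/5$,
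$$
\sum_{n\les N}\alpha(n)G(n)\ll N^{\varepsilon}\bigl(N^{\delta}+\Sigma_1+\Sigma_2\bigr),
$$
where
$$
\Sigma_1=\sum_{m\les N^{2\delta}}\max_{I\subset[1,N/m]}\Bigl|\sum_{n\in I}G(mn)\Bigr|,\qquad
\Sigma_2=\max\sum_{n\les N/N'}\Bigl|\sum_{\substack{N'<m\les2N'\\ mn\les N}}c_mG(mn)\Bigr|.
$$
The last maximum is over $N^\delta\les N'\les N^{1-\delta}$ and $|c_m|\les1$.

For each $m$ in $\Sigma_1$ we use Proposition~\ref{prop2} with $r=0$, $R_i=P_i(mn)$ and $N_0=\floor{N/m}\ges N^{1/2}$. Here $H\ll N^{2d\delta}$ with $d=\max\deg P_i$, and the exponents $C,c$ do not depend on our $\delta$. We fix $\delta$ so small that $\Sigma_1\ll N^{1-c/2}$.

By Cauchy's inequality, for some $N'$ in the above range,
$$
\Sigma_2^2\les\frac N{N'}\sum_{m_1,m_2\les2N'}\ \max_{I\subset[1,N/N']}\Bigl|\sum_{n\in I}G(m_1n)\overline{G(m_2n)}\Bigr|.
$$
The factor $\chi(m_1n)\overline{\chi(m_2n)}$ is $q$-periodic in $n$. The $2s$ polynomials $P_i(m_1n)$, $P_i(m_2n)$ have the derivatives $m_1P_i'(m_1n)$, $m_2P_i'(m_2n)$, which are pairwise non-proportional in $\Z[m_1,m_2,n]$. Proposition~\ref{prop2} with $r=2$ gives $\Sigma_2^2\ll N^{2-c'}$ for some $c'>0$, and the result follows.

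\section{Proof of Proposition~\ref{prop2}: a sparse set of positions}\label{s_positions}

We may assume that $d\ges2$. Put $D=16d(d+1)^{d+1}$, let $\ell\ges\max(2,s)$ be an integer, and set
$$
M=D^{\ell},\qquad Z=\Bigl\{z\in\Z:\ \norm{z/D^j}\ges1/D\ \text{ for } j=1,\dots,\ell\Bigr\}.
$$
The set $Z$ is $M$-periodic, and its distance from $M\Z$ is at least $M/D$. The lowest $\ell$ digits in base $D$ of an element of $Z$ are non-zero, so $Z$ has density at most $(1-1/D)^\ell$.

\begin{lemma}\label{positions}
There are a set $K\subset\{0,\dots,M-1\}$ with $0\in K$ and $|K|\ges\max(2,s)$, and an integer $y_0\ges2$, such that

i) $y_0-dK\subset Z\cap(0,M)$;

ii) for every integer $y\ne y_0$ there is $k\in K$ with
$$
y-k-(d-1)K\subset Z\qquad\text{and}\qquad y-k\notin y_0-K .
$$
\end{lemma}

\begin{proof}
Let $K_0=\{0\}\cup\{4(d+1)^i:0\les i\les d+1\}$. The elements of $dK_0$ are multiples of $4$ in $[0,D/4]$. By the uniqueness of expansions in base $d+1$, each of them determines its non-zero summands. Put
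$$
K=\Bigl\{\sum_{0\les j<\ell}k_jD^j:\ k_j\in K_0\Bigr\},\qquad y_0=\frac D2\sum_{0\les j<\ell}D^j .
$$
The $\ell$ digits in base $D$ of any element of $y_0-dK$ lie in $[D/4,D/2]$. This gives i).

Now fix $y\ne y_0$. For each $0\les j<\ell$, at most one element of $dK_0$ is at distance less than $2$ from $y/D^j+D\Z$. It has at most $d$ non-zero summands, while $K_0$ has $d+2$ non-zero elements. So we can choose distinct non-zero $k_j,k_j'\in K_0$ which are not among these summands. Let $k=\sum k_jD^j$ and $k'=\sum k_j'D^j$.

An element of $y-k-(d-1)K$ has the form $z=y-\sum u_jD^j$ with $u_j\in k_j+(d-1)K_0$. By our choice, $y/D^j-u_j$ is at distance at least $2$ from $D\Z$. We have
$$
\frac z{D^j}\equiv\frac y{D^j}-u_j-\sum_{i<j}u_iD^{i-j}\pmod D,
$$
and the last sum lies in $[0,1)$. Hence $\norm{z/D^{j+1}}\ges1/D$ for all $j<\ell$, that is, $z\in Z$. The same holds with $k'$ in place of $k$.

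It remains to show that $k$ or $k'$ satisfies the second condition in ii). Otherwise $y-k=y_0-l$ and $y-k'=y_0-l'$ with $l,l'\in K$, so $k+l'=k'+l$. There are no carries in these additions, and therefore $k_j+l_j'=k_j'+l_j$ for all $j$. Such a sum determines its summands, and $k_j\ne k_j'$, so $k_j=l_j$. Then $k=l$ and $y=y_0$, a contradiction.
\end{proof}

We now introduce the remaining parameters. Let $g=b^\gamma$ with a positive integer $\gamma$, and let $\Pi=g^M$. We use a new variable $L\in\{1,\dots,\Pi\}$. Let $\mathcal Q$ be the set of monomials in $\bm m,n,L$ which have total degree at most $d$ and are divisible by $L$. For $Q\in\mathcal Q$ put
$$
S_Q=Q(N_1,\dots,N_r,N_0,\Pi),\qquad Z_Q=\{z\in Z:\ 1<g^z\les S_Q\}.
$$
In Section~\ref{s_final} we choose constants $\ell$ and $c_0>0$, and an integer $\gamma$, such that
\begin{gather}
N^{c_0}\les\Pi\les N^{\delta/10},\label{P1}\\
\norm{\frac{\log S_Q}{\log\Pi}}\les\frac1{2D}\quad\text{for all } Q\in\mathcal Q,\label{P2}\\
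(d+4)\sum_{Q\in\mathcal Q}|Z_Q|\les\frac{M}{2^{d+2}D}.\label{P3}
\end{gather}
In particular, $M$ and $|K|$ are bounded, and $g$ is at least a fixed power of $N$. By~\eqref{P2}, the number $\log_gS_Q$ is within $M/(2D)$ of $M\Z$. So for every positive $z\in Z$,
\begin{equation}\label{gap}
\text{either}\quad \Pi^{1/D}\les g^z\les S_Q\,\Pi^{-1/(2D)}\quad\text{or}\quad g^z\ges S_Q\,\Pi^{1/(2D)} .
\end{equation}
Note also that $\Pi^{1/(2D)}\ges g^{d+4}$, as $\ell\ges2$. Finally, we may assume that $H^{2s}\les g^{1/8}$, since otherwise~\eqref{main} is trivial for large $C$.

\section{Proof of Proposition~\ref{prop2}: removing the blocks of digits}\label{s_blocks}

Since $q_0/\lambda=b-1$, we can write
\begin{equation}\label{Taylor}
\frac{R_i(\bm m,n+q_0L)-R_i(\bm m,n)}{\lambda}=\sum_{Q\in\mathcal Q}c_{i,Q}\,Q(\bm m,n,L)
\end{equation}
with integers $c_{i,Q}\ll H$. Let $\mathcal Q_1\subset\mathcal Q$ consist of the monomials of degree one in $L$. Their contribution to~\eqref{Taylor} is $(b-1)L\,\partial R_i/\partial n$. Hence the linear forms
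$$
\mathcal L_i(\bm u)=\sum_{Q\in\mathcal Q_1}c_{i,Q}u_Q\qquad(1\les i\les s)
$$
are non-zero and pairwise non-proportional.

For each $i\ges2$, a non-zero $2\times2$ minor gives an integer vector of size $O(H)$ at which $\mathcal L_i$ vanishes and $\mathcal L_1$ does not. We rescale these vectors, and a basis vector at which $\mathcal L_1\ne0$, so that $\mathcal L_1$ takes the same positive value $E$ at all of them. Since $|K|\ges s$, we obtain integer vectors $\bm u_k$, $k\in K$, such that
\begin{equation}\label{vectors}
\mathcal L_1(\bm u_k)=E\ \text{ for all } k,\qquad\text{and for each } i\ges2,\ \ \mathcal L_i(\bm u_k)=0\ \text{ for some } k.
\end{equation}
The entries of $\bm u_k$ and the values $\mathcal L_i(\bm u_k)$ are $O(H^{2s})$, so they are at most $g^{1/4}$ in absolute value. Define
$$
\bm\Theta=(\Theta_Q)_{Q\in\mathcal Q_1}=\sum_{k\in K}g^{y_0-k-1}\bm u_k,\qquad \Theta_Q=0\quad\text{for } Q\notin\mathcal Q_1 .
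$$
These are integers with $|\Theta_Q|\les\Pi$. For every integer $z$ we have, modulo one,
\begin{equation}\label{target}
\frac{\mathcal L_i(\bm\Theta)}{g^z}\equiv
\begin{cases}
\mathcal L_i(\bm u_k)/g+O(g^{-7/4})&\text{if } z=y_0-k,\ k\in K,\\
O(g^{-7/4})&\text{if } z\notin y_0-K.
\end{cases}
\end{equation}

A triple $(\bm m,n,L)$ with $1\les m_j\les N_j$, $1\les n\les N_0$ and $1\les L\les\Pi$ will be called \textit{admissible} if
\begin{equation}\label{admissible}
\norm{\frac{Q(\bm m,n,L)-\Theta_Q}{g^z}}\les g^{-d-2}\qquad\text{for all } Q\in\mathcal Q,\ z\in Z .
\end{equation}
Put $Y=\floor{g^{1/8}}$ and $\mathcal T=\{0,\dots,Y^2-1\}^K$, and divide $\mathcal T$ into cubes of side $Y$. For $\bm t\in\mathcal T$ and $x\in\Z$ let
$$
\varrho(\bm t)=q_0\sum_{k\in K}g^kt_k\in[0,\Pi],\qquad
\Gamma(x)=e\biggl(\xi_1\sum_{0\les j<\gamma}\psi_{(y_0-1)\gamma+j}(\delta_j(x))\biggr).
$$

\begin{lemma}\label{cutting}
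Let $(\bm m,n,L)$ be admissible, and let $G(\cdot)$ be the term of the inner sum in~\eqref{main}, for this $\bm m$ and any $\chi,\bm\beta$. After a change at $O(|\mathcal T|/Y)$ points, the function $\bm t\mapsto G(n+L\varrho(\bm t))$ has on each of the cubes the form
\begin{equation}\label{form}
\Gamma\Bigl(\beta+E\sum_{k\in K}t_k\Bigr)\prod_{k\in K}F_k(\bm t),
\end{equation}
where $\beta\in\Z$, $|F_k|\les1$, and $F_k$ does not depend on $t_k$.
\end{lemma}

\begin{proof}
Let $X_i(\bm t)=R_i(\bm m,n+L\varrho(\bm t))/\lambda+\beta_i$. For $y\ges1$, the digits of $X_i(\bm t)$ in the positions $(y-1)\gamma\les j<y\gamma$ form the number
$$
\Delta_{i,y}(\bm t)=\floor{g\{X_i(\bm t)/g^y\}} .
$$
Choose a bounded $y_1>y_0$ with $g^{y_1}\ges N^{d+2}$. Then $G(n+L\varrho(\bm t))$ is the product of $\chi(n+L\varrho(\bm t))$ and of factors of modulus one, each depending on a single number $\Delta_{i,y}(\bm t)$ with $y\les y_1$ or on a single number $\floor{X_i(\bm t)/g^{y_1}}$. Since $j_0\les\gamma$ and $y_0\gamma\les\log N\les j_1$, the factor with $(i,y)=(1,y_0)$ is $\Gamma(\Delta_{1,y_0}(\bm t))$. The factor $\chi$ does not depend on $t_k$ for $k\ne0$, because $q$ divides $q_0g$.

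By~\eqref{Taylor}, writing $a$ for the degree of $Q$ in $L$, we have
\begin{equation}\label{expansion}
\frac{X_i(\bm t)-X_i(\bm 0)}{g^y}=\sum_{Q\in\mathcal Q}\ \sum_{k_1,\dots,k_a\in K}c_{i,Q}\,\frac{Q(\bm m,n,L)}{g^{\,y-k_1-\dots-k_a}}\,t_{k_1}\cdots t_{k_a}.
\end{equation}
Consider a term with $y-k_1-\dots-k_a\in Z$. By~\eqref{admissible}, replacing $Q(\bm m,n,L)$ by $\Theta_Q$ changes its coefficient by an integer plus $O(g^{-d-7/4})$. Also, $t_{k_1}\cdots t_{k_a}\les g^{a/4}$.

Let $y\ne y_0$, and take $k$ from Lemma~\ref{positions}~ii). As $0\in K$, the last remark applies to all the terms containing $t_k$. Together with the second case of~\eqref{target}, this gives
\begin{equation}\label{cylinder}
\frac{X_i(\bm t)}{g^y}\equiv\Phi(\bm t)+\phi(\bm t)\pmod1,
\end{equation}
where $\Phi$ does not depend on $t_k$, and $\phi$ is a real polynomial of degree at most $d$ with $\phi\ll g^{-3/2}$ on $\mathcal T$.

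For $y=y_0$ the remark applies to all the terms of~\eqref{expansion}, by Lemma~\ref{positions}~i). The first case of~\eqref{target} gives
$$
\frac{X_i(\bm t)}{g^{y_0}}\equiv\frac{X_i(\bm 0)}{g^{y_0}}+\frac1g\sum_{k\in K}\mathcal L_i(\bm u_k)t_k+\phi(\bm t)\pmod1
$$
with $\phi$ as before. If $i\ges2$, then by~\eqref{vectors} this is again of the form~\eqref{cylinder} for some $k$. If $i=1$, we get
\begin{equation}\label{kept}
\Delta_{1,y_0}(\bm t)\equiv E\sum_{k\in K}t_k+\floor{X_1(\bm 0)g^{1-y_0}+g\phi(\bm t)}\pmod g .
\end{equation}

Suppose that a real polynomial in one variable, of degree at most $d$, varies by less than $1$ on an interval of integers. Then its integer part changes at most $2d$ times there, since it is determined by the sign of a polynomial of degree at most $d$. Thus, in the situation~\eqref{cylinder}, the function $\Delta_{i,y}$ changes at most $2d$ times on each line in the direction $t_k$. So rounding $t_k$ down to a multiple of $Y$ alters it at $O(|\mathcal T|/Y)$ points, and makes it independent of $t_k$ on every cube.

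The same argument applies to $\floor{X_i(\bm t)/g^{y_1}}$ in any direction, because $X_i(\bm t)-X_i(\bm 0)\ll HN^d$. Finally, we apply it to the integer part in~\eqref{kept} in all the directions, one after another. This makes that integer part constant on every cube. As $\Gamma$ is $g$-periodic, we arrive at~\eqref{form}.
\end{proof}

\section{Proof of Proposition~\ref{prop2}: distribution of the admissible triples}\label{s_weight}

In this section we show that the sets $n+L\varrho(\mathcal T)$ coming from admissible triples cover the range of summation almost evenly.

Fix a smooth function $\varphi_0\ges0$ supported in $[-1,1]$, with integral $1$ and with non-negative Fourier transform. Let $\varphi$ be the $1$-periodization of $g^{d+2}\varphi_0(g^{d+2}x)$. For arbitrary integer arguments put
$$
W(\bm m,n,L)=\prod_{Q\in\mathcal Q}\ \prod_{z\in Z_Q}\varphi\biggl(\frac{Q(\bm m,n,L)-\Theta_Q}{g^z}\biggr).
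$$
By~\eqref{P3} we have $0\les W\ll\Pi$.

A triple in our ranges with $W\ne0$ is admissible. Indeed, \eqref{admissible} holds for $z\in Z_Q$ by the definition of $\varphi$, and it is trivial for $z\les0$. For the other $z\in Z$ it follows from~\eqref{gap} and $|Q-\Theta_Q|\les2S_Q$.

We need a version of Weyl's inequality. In the next two lemmas the averages are over $1\les m_j\les N_j$, $1\les n\les N_0$ and $1\les L\les\Pi$.

\begin{lemma}\label{Weyl}
Let $Q\in\mathcal Q$, and let $\Phi\in\R[\bm m,n,L]$ have the same total degree as $Q$. Assume that the coefficient $\theta$ of $Q$ in $\Phi$ is rational, with reduced denominator $q'$ satisfying
$$
\Pi^{1/(2D)}\les q'\les S_Q\,\Pi^{-1/(2D)} .
$$
Then
$$
\mathcal S:=\E_{\bm m,n}\Bigl|\E_Le\bigl(\Phi(\bm m,n,L)\bigr)\Bigr|\ll\Pi^{-1/(2^{d+1}D)} .
$$
\end{lemma}

\begin{proof}
We have $\mathcal S=\E_{\bm m,n,L}e(\Phi+\Psi)$ for some real function $\Psi(\bm m,n)$. Write $Q=v_1\cdots v_pL$, where $p\les d-1$ and each $v_l$ is one of the variables. We apply Weyl differencing in $v_1,\dots,v_p$, with steps $h_1,\dots,h_p$ bounded by the lengths of the corresponding ranges. The resulting phase is linear in $L$, with the coefficient $Q!\,\theta h_1\cdots h_p$, where $Q!$ is the product of the factorials of the exponents of $Q$. Summing over $L$ first, we get
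$$
\mathcal S^{2^p}\ll\frac1{S_Q}\sum_{h_1,\dots,h_p}\min\Bigl(\Pi,\ \norm{Q!\,\theta h_1\cdots h_p}^{-1}\Bigr).
$$
All the ranges have length at least $\Pi$, so the terms with some $h_l=0$ contribute $O(1/\Pi)$. For the other terms we use the divisor bound and the estimate~\cite[Lemma~2.2]{Vaughan}
$$
\sum_{1\les h\les J}\min\bigl(\Pi,\norm{\theta h}^{-1}\bigr)\ll J\Pi\Bigl(\frac1{q'}+\frac1\Pi+\frac{q'}{J\Pi}\Bigr)\log(2Jq')
$$
with $J=d!\,S_Q/\Pi$. Hence $\mathcal S^{2^{d-1}}\ll N^\varepsilon\Pi^{-1/(2D)}\ll\Pi^{-1/(4D)}$.
\end{proof}

\begin{lemma}\label{covering}
There is a number $W_0\ges1$ such that, uniformly in $\varrho\in\Z$,
$$
\E_{\bm m,n}\Bigl|\E_LW(\bm m,n-\varrho L,L)-W_0\Bigr|\ll\Pi^{-1/(2^{d+2}D)} .
$$
\end{lemma}

\begin{proof}
We expand each factor of $W$ into its Fourier series. The coefficients $\hat\varphi(h)$ lie in $[0,1]$, with $\hat\varphi(0)=1$, and they decay faster than any power of $|h|/g^{d+2}$. The number of factors is bounded. So we may keep only the frequencies $|h_{Q,z}|\les g^{d+3}$, with a total error $O(1/N)$. By~\eqref{P3}, at most $\Pi^{1/(2^{d+2}D)}$ terms remain. Each of them has the form
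$$
\prod_{Q,z}\hat\varphi(h_{Q,z})\cdot e\biggl(\sum_{Q\in\mathcal Q}\theta_Q\bigl(Q(\bm m,n-\varrho L,L)-\Theta_Q\bigr)\biggr),\qquad\theta_Q=\sum_{z\in Z_Q}\frac{h_{Q,z}}{g^z}.
$$
Let $W_0$ be the sum of the terms in which all $\theta_Q$ vanish. These terms are non-negative constants, and one of them equals $1$. So $W_0\ges1$.

Consider any other term. Among the monomials $Q$ with $\theta_Q\ne0$ take those of the largest total degree, and among these take one of the smallest degree in $L$. The substitution $n\mapsto n-\varrho L$ changes a monomial by monomials of the same total degree and of larger degree in $L$. So the phase has the same total degree as $Q$, and its coefficient at $Q$ is $\theta_Q$.

By~\eqref{gap}, the denominator of $\theta_Q$ is at most $S_Q\Pi^{-1/(2D)}$, and
$$
0<|\theta_Q|\les g^{d+4}\,\Pi^{-1/D}\les\Pi^{-1/(2D)} .
$$
The last inequalities show that the reduced denominator is at least $\Pi^{1/(2D)}$. It remains to apply Lemma~\ref{Weyl} and sum over the terms.
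\end{proof}

\section{Proof of Proposition~\ref{prop2}: the remaining block}\label{s_Gowers}

Here we use the assumption that $a_{j,1},\dots,a_{j,b-1}$ are not all equal.

\begin{lemma}\label{Gowers}
Let $\kappa\ges2$. There is $c_1=c_1(b,A,\kappa,\eta)>0$ such that, for all integers $\beta$ and $1\les\rho\les\gamma$, and all functions $F_k$ with $|F_k|\les1$ and $F_k$ independent of $t_k$,
$$
\E_{0\les t_1,\dots,t_\kappa<b^\rho}\Gamma(\beta+t_1+\dots+t_\kappa)\prod_{k=1}^\kappa F_k(\bm t)\ll b^{-c_1\rho}.
$$
\end{lemma}

\begin{proof}
The range of $\beta+t_1$ is covered by two intervals of the form $[ab^\rho,(a+1)b^\rho)$, and its indicator function can be included in $F_2$. So we may assume that $b^\rho$ divides $\beta$. We apply Cauchy's inequality once in each variable. This removes the functions $F_k$ and bounds the $2^\kappa$-th power of the absolute value of the average by
$$
\mathcal E=\E_{\bm t^{(0)},\bm t^{(1)}}\ \prod_{\bm\omega\in\{0,1\}^\kappa}\Gamma\Bigl(\beta+t_1^{(\omega_1)}+\dots+t_\kappa^{(\omega_\kappa)}\Bigr)^{(-1)^{\omega_1+\dots+\omega_\kappa}} .
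$$

Fix $l$ with $b^l\ges\kappa$. Starting from the position $0$, mark off $\floor{\rho/(2l+1)}$ consecutive windows of $2l+1$ digits. The carries entering a window in the $2^\kappa$ additions form a vector $\bm c=(c_{\bm\omega})$ with $0\les c_{\bm\omega}<\kappa$. Let $\mathcal E_i(\bm c)$ be the average of the part of the product coming from window $i$ and all higher positions, when the carries entering window $i$ are $\bm c$. Then $\mathcal E=\mathcal E_0(\bm 0)$ and $|\mathcal E_i|\les1$. Moreover, $\mathcal E_i(\bm c)$ is an average, over the $b^{2\kappa(2l+1)}$ choices of digits in window $i$, of a number of modulus one times $\mathcal E_{i+1}(\bm c')$, where $\bm c'$ is the vector of outgoing carries. We compare two of these choices.

In the first choice all the digits are zero. The sums in the window are then $c_{\bm\omega}$, and $\bm c'=\bm 0$.

For the second choice, let $\psi_j$ be the function attached to the top position of the window, and take $1\les u\les b-2$ with $a_{j,u}\ne a_{j,u+1}$. Inside the window we give the variables the values
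\begin{gather*}
t_1^{(0)}=b^l(b^l-\kappa+1)+b^{2l}(u-1),\qquad t_k^{(0)}=0\quad(k\ges2),\\
t_k^{(1)}=t_k^{(0)}+b^l\quad(k<\kappa),\qquad t_\kappa^{(1)}=b^{2l}.
\end{gather*}
The sums in the window are now
$$
c_{\bm\omega}+b^l\bigl(b^l-\kappa+1+\omega_1+\dots+\omega_{\kappa-1}\bigr)+b^{2l}(u-1+\omega_\kappa).
$$
Their lowest $l$ digits are the same as in the first choice. The next $l$ digits do not depend on $\omega_\kappa$, so their contribution cancels in the product. The top digit is $u-1+\omega_\kappa+\omega_1\cdots\omega_{\kappa-1}\les b-1$, and again $\bm c'=\bm 0$. Hence the two choices give numbers of modulus one whose ratio is
$$
e\bigl(\pm\xi_1(\psi_j(u+1)-2\psi_j(u)+\psi_j(u-1))\bigr)=e\bigl(\pm\xi_1(a_{j,u+1}-a_{j,u})\bigr).
$$

Since $a_{j,u+1}-a_{j,u}$ divides $A!$, we have $\norm{\xi_1(a_{j,u+1}-a_{j,u})}\ges\eta/A!$. It follows that
$$
\max_{\bm c}|\mathcal E_i(\bm c)|\les(1-c_2)\max_{\bm c}|\mathcal E_{i+1}(\bm c)|
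$$
with $c_2=c_2(b,A,\kappa,\eta)>0$. Iterating over the windows proves the lemma.
\end{proof}

We apply this to~\eqref{form} with $\kappa=|K|$. After a translation the cube is $\{0,\dots,Y-1\}^K$. Choose $\rho$ with $EY\les b^\rho<bEY$, so that $\rho\les\gamma$, and pass to the variables $t_k'=Et_k$. The condition $t_k'\in\{0,E,\dots,(Y-1)E\}$ involves a single variable, so it can be included in one of the functions $F_{k'}$ with $k'\ne k$. Thus the average of~\eqref{form} over the cube is $O(E^{|K|}Y^{-c_1})$. We may assume that $c_1\les1$. By Lemma~\ref{cutting}, every admissible triple satisfies
\begin{equation}\label{local}
\E_{\bm t\in\mathcal T}G\bigl(n+L\varrho(\bm t)\bigr)\ll H^{2s|K|}\,Y^{-c_1}.
\end{equation}

\section{Proof of Proposition~\ref{prop2}: choice of the parameters}\label{s_final}

First we collect the estimates. For each $\bm m$ fix $I=I(\bm m)$, $\chi$ and $\bm\beta$. Let $G^*(\bm m,n)$ be the term of the inner sum in~\eqref{main} for $n\in I$, and zero for $n\notin I$. We multiply it by a factor of modulus one, depending on $\bm m$, which makes its sum over $n$ non-negative. We have to bound
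$$
\Sigma=\E_{\bm m}\frac1{N_0}\sum_{n\in\Z}G^*(\bm m,n).
$$
We use Lemma~\ref{covering} with $\varrho=\varrho(\bm t)$, replace $n$ by $n+L\varrho(\bm t)$, and average over $\bm t\in\mathcal T$. This gives
$$
W_0\Sigma=\E_{\bm m,L}\frac1{N_0}\sum_{n\in\Z}W(\bm m,n,L)\E_{\bm t\in\mathcal T}G^*\bigl(\bm m,n+L\varrho(\bm t)\bigr)+O\bigl(\Pi^{-1/(2^{d+2}D)}\bigr).
$$
Recall that $0\les L\varrho(\bm t)\les\Pi^2$, $W\ll\Pi$ and $N_0\ges\Pi^{10}$. So the integers $n$ within $\Pi^2$ of an endpoint of $I$ contribute $O(\Pi^{-7})$. For any other $n$ with a non-zero contribution, all the points $n+L\varrho(\bm t)$ lie in $I$ and the triple is admissible, so~\eqref{local} applies. The total weight of these triples is $O(W_0)$, by Lemma~\ref{covering} with $\varrho=0$. Dividing by $W_0\ges1$, we obtain
$$
\Sigma\ll H^{2s|K|}\,Y^{-c_1}+\Pi^{-1/(2^{d+2}D)} .
$$
By~\eqref{P1}, this is the bound~\eqref{main}.

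It remains to satisfy \eqref{P1}--\eqref{P3}. Put $u_0=\lceil10/\delta\rceil$ and $u_1=u_0(4dD)^{r+1}$. By Dirichlet's theorem on simultaneous approximation, there is a multiple $u$ of $u_0$ with $u_0\les u\les u_1$ and
$$
\norm{u\,\frac{\log N_j}{\log N}}\les\frac1{4dD}\qquad(0\les j\les r).
$$
The number $u_1$ does not depend on $\ell$. So we can fix $\ell\ges\max(2,s)$ such that
$$
(d+4)\,|\mathcal Q|\,(2du_1+1)\Bigl(1-\frac1D\Bigr)^{\ell}\les\frac1{2^{d+2}D},
$$
and then take
$$
\gamma=\floor{\frac{\log N}{uM\log b}},\qquad c_0=\frac1{2u_1}.
$$
We have $\Pi\les N^{1/u}$ and $\log\Pi=(\log N)/u+O(1)$, which gives~\eqref{P1}. It also gives $\norm{\log N_j/\log\Pi}\les1/(2dD)$ for all $j$, and~\eqref{P2} follows because the monomials have degree at most $d$. Finally, $S_Q\les N^d\les\Pi^{2du_1}$. So $Z_Q$ is contained in $2du_1+1$ periods of $Z$, each of which has at most $(1-1/D)^\ell M$ elements. By the choice of $\ell$ this implies~\eqref{P3}, and Proposition~\ref{prop2} is proved.

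\end{document}
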